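\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Cn}{\mathbf C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfe}{\mathsf e}
\newcommand{\del}{\partial}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Minimal submanifolds with prescribed singular sets]{Minimal submanifolds with prescribed singular sets\\ and cylindrical tangent cones}
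\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mazzeo and Parker deformed the product of a circle with a minimal cone into nonproduct minimal submanifolds, under a spectral rigidity hypothesis which excludes all hypersurfaces. We construct such deformations for every regular minimal cone and for edges of every dimension, and we prescribe the singular set and the tangent cones. This proves their surjectivity conjecture, with the sharp threshold. Locally, every real-analytic submanifold, with any real-analytic field of regular minimal cones, is the singular set of a minimal submanifold. We also show that spectral rigidity is necessary and sufficient for solvability with arbitrary small boundary values. The main tool is a Carleman estimate in spaces of functions analytic along the edge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Minimal submanifolds can be singular even when they minimize area, as the Simons cone shows \cite{BDG}. Regularity theory restricts the size and structure of their singular sets. This article concerns the complementary problem of deciding which singular sets occur.

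For isolated singularities, Caffarelli, Hardt and Simon \cite{CHS} showed that every regular minimal cone has an infinite-dimensional family of minimal deformations with the same tangent cone. Hardt and Simon \cite{HS} found minimizing examples among these. Much less is known for singular sets of positive dimension, where the simplest tangent cones are cylinders $\R^k\times\Cn$ \cite{Si93}. There are products, complex varieties, and the equivariant examples of Smale \cite{Sm}. Sz\'ekelyhidi \cite{Sz} realized cylindrical tangent cones at isolated singular points. Simon's hypersurfaces with arbitrary closed singular sets \cite{Si23}, shown to be minimizing by Liu \cite{Liu}, require a change of the ambient metric.

Two recent papers are closest to ours. Mazzeo and Parker \cite{MP}, answering a question of Simon, used Nash--Moser theory to deform $S^1\times\Cn$ when the link of $\Cn$ is \emph{spectrally rigid}. This condition holds for three Veronese embeddings and never holds in codimension one. They proved that the resulting singular curves are analytic, and conjectured that every small curve which is holomorphic in a strip of half-width greater than $1$ arises. Halavati and Spolaor \cite{HaSp} proved that, under cylindrical decay hypotheses, a singular stratum and its tangent cones are always real analytic.

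We remove spectral rigidity from the existence theory, prove the conjecture, and prove a converse to the theorem of Halavati and Spolaor.

\subsection{Main Results}
Let $\Sigma^{n-1}\subseteq S^{N-1}$, $n\ge2$, be a closed embedded minimal submanifold other than a great sphere. Let $\Cn$ be the cone over $\Sigma$; we call such cones \emph{regular}. For $k\geq1$ put $T^k=\R^k/2\pi\mathbb Z^k$ and $X_0=T^k\times(\Cn\cap\overline B_1)$.

Let $L_\Sigma$ be the Jacobi operator on $N\Sigma$, normalized as in \cite{MP} so that the normal components of translations and rotations have eigenvalues $0$ and $n-1$. Fix a complement $\mathfrak k\subseteq\mathfrak{so}(N)$ to the rotations tangent to $\Sigma$. Let $\cO$ be the orthogonal complement of the translation and rotation fields in the sum of the eigenspaces with $\lambda\le n-1$. Spectral rigidity means that $\cO=0$. Fix $\epsilon\in(0,\frac14)$ so that every eigenvalue $\lambda>n-1$ obeys $\lambda+\frac{(n-2)^2}4>(\frac n2+2\epsilon)^2$.

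Fix a smooth cut-off $\chi$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. For $p\in\mathrm{Hom}(\R^k,\R^N)$ and $\alpha\in\mathfrak k$, put $B(p,\alpha)=(I+pp^T)^{1/2}e^\alpha$. The component of $(0,By)$ normal to the graph of $p$ has length $|y|$. Hence
\[
\Cn(p,\alpha):=\{(t,\,pt+B(p,\alpha)y):t\in\R^k,\ y\in\Cn\}
\]
is congruent to $\R^k\times\Cn$. For a section $v(t,r,x)\in N_x\Sigma$, let $|v|_{j,\epsilon}$ be the supremum of $r^{-\epsilon}$ times its derivatives of order at most $j$ with respect to $\del_t$, $r\del_r$ and $\nabla_\Sigma$.

\begin{defn}\label{def}
Let $(\xi,\alpha):T^k\to\R^N\oplus\mathfrak k$ be smooth, and let $|v|_{j,\epsilon}<\infty$ for all $j$. The {\bf edge submanifold} $X=X(\xi,\alpha,v)\subseteq T^k\times\R^N$ is the closure of the image of
\[
(t,r,x)\longmapsto\big(t,\ \chi(r)\xi+r\,B(\chi(r)d\xi,\chi(r)\alpha)\exp_xv\big),\qquad 0<r\le1,\quad x\in\Sigma,
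\]
where $\exp$ is the exponential map of the sphere. We set $\|X\|_j=\|(\xi,\alpha)\|_{C^j}+|v|_{j,\epsilon}$, and call $\varrho=v|_{r=1}$ the {\bf boundary value} of $X$.
\end{defn}

We always assume that $\|X\|_2$ is small. Then $X$ is embedded away from the graph $\Gamma_\xi$ of $\xi$. We call $X$ minimal if its regular part is; since $n\ge2$, it is then stationary across $\Gamma_\xi$. Write $|D|$ for the Fourier multiplier $|\ell|$ on $T^k$, and put $\cD^\sigma=e^{-\sigma|D|}L^2(T^k)$.

\begin{thm}\label{main}
Let $\Cn$ be any regular minimal cone, $k\ge1$, and $1\le R<\sigma$. There is $\delta>0$ such that for every $(\xi,\alpha)$ with $\|(\xi,\alpha)\|_{\cD^\sigma}<\delta$ there is a minimal edge submanifold $X=X(\xi,\alpha,v)$ with the following properties.
\begin{enumerate}
\item[(I)] $\mathrm{sing}\,X=\Gamma_\xi$.
\item[(II)] The unique tangent cone at $(t,\xi(t))$ is $\Cn(d\xi(t),\alpha(t))$.
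\item[(III)] $\|X\|_j\le C_j\|(\xi,\alpha)\|_{\cD^\sigma}$ for all $j$, and $X$ extends minimally to $r\le R$ with the same bounds.
\end{enumerate}
\end{thm}

If $\xi$ is not constant, $X$ is not a product. Thus nonproduct deformations exist for every cone, including every hypersurface cone. By (III), the map from boundary values to singular sets is locally onto $\cD^\sigma$ for each $\sigma>1$. For $k=1$ and $\cO=0$ this is \cite[Conjecture 1.7]{MP}. (That paper factors out translations and places the boundary at unit normal distance from $\Gamma_\xi$. Taking $R>1$ lets us truncate $X$ there instead.)

The method also applies far from products. Let $\Gamma^k$ be a real-analytic submanifold of a real-analytic Riemannian manifold $M^{k+N}$. An {\bf analytic field of regular minimal cones} $\Cn_z\subseteq N_z\Gamma$ is one whose links are locally given by embeddings $\Theta(z,\cdot)$ of a fixed $\Sigma$, with $\Theta$ real analytic.

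\begin{thm}\label{germ}
Let $\Cn_z$ be an analytic field of regular minimal cones along $\Gamma$.
\begin{enumerate}
\item[(I)] Each $z_0\in\Gamma$ has a neighborhood $U\subseteq M$ containing a relatively closed minimal submanifold $X$ with $\mathrm{sing}\,X=\Gamma\cap U$, whose unique tangent cone at each $z\in\Gamma\cap U$ is $T_z\Gamma\oplus\Cn_z$.
\item[(II)] If $\Gamma$ is closed and $\Cn_z$ is constant in a global analytic orthonormal frame of $N\Gamma$, then $U$ may be taken to contain $\Gamma$.
\end{enumerate}
\end{thm}

Part (I) shows that, locally, the analyticity proved in \cite[Theorem A]{HaSp} is the only constraint on such a stratum and its tangent cones.

\begin{cor}\label{simons}
Let $\Cn\subseteq\R^8$ be the Simons cone. The hypersurfaces of Theorem \ref{main} are area-minimizing if $\delta$ is small. So are those of Theorem \ref{germ}, with $\Cn_z=\Cn$ in an analytic orthonormal frame, after shrinking $U$. In particular, every closed embedded analytic curve in $\R^9$ is the singular set of a hypersurface which minimizes area in a neighborhood of the curve.
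\end{cor}

The last theorem determines the role of spectral rigidity. Fix $s=2(k+n)+4$ and $j_0=s+k+6$. For a small fixed $\delta_0$, let $\mathscr M$ be the set of minimal edge submanifolds with $\|X\|_{j_0}<\delta_0$, and let $\mathscr B$ be the set of their boundary values.

\begin{thm}\label{bvp}
For every regular minimal cone and every $k\ge1$, the following hold.
\begin{enumerate}
\item[(I)] Each $X\in\mathscr M$ is determined by $\varrho$. For each $\sigma<1$, if $\|\varrho\|_{H^{s+3/2}}$ is small enough, then $\|(\xi,\alpha)\|_{\cD^\sigma}\le C_\sigma\|\varrho\|_{H^{s+3/2}}$.
\item[(II)] If $\cO=0$, then $\mathscr B$ contains a neighborhood of $0$ in $C^\infty(T^k\times\Sigma;N\Sigma)$, and $(\xi,\alpha)$ depends real-analytically on $\varrho$ in the $H^{s+3/2}$ norm.
\item[(III)] In general, the tangent cone to $\mathscr B$ at $0$ in $H^{s+3/2}$ is $\{\varrho:\varrho(t,\cdot)\perp\cO\text{ for all }t\}$. In particular, it has infinite codimension if $\cO\ne0$.
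\end{enumerate}
\end{thm}

Here the tangent cone is the set of limits of $\varrho_i/\theta_i$ with $\varrho_i\in\mathscr B$ and $\theta_i\downarrow0$. Parts (I) and (II) extend the existence and analyticity statements of \cite[Theorems 1.2 and 1.6]{MP} to all $k$, without Nash--Moser theory. No finite-dimensional condition on $\varrho$ appears, because we do not normalize by rigid motions. Part (III) confirms the infinite codimension predicted in \cite[Remark 1.5]{MP}.

\begin{rem}
By Theorem \ref{bvp}(I), Theorem \ref{main} fails for every $\sigma<1$. We do not decide the endpoint $\sigma=1$. Nor do we treat Theorem \ref{germ}(II) for twisted or varying fields of cones.
\end{rem}

\subsection{Outline}
Prescribing the singular set is a Cauchy problem at $r=0$ in the finitely many low eigenmodes of $L_\Sigma$. We solve it in spaces whose radius of analyticity in $t$ is $\sigma_1-\kappa r$. Such spaces, with $\kappa<1$, appear in \cite{MP}, and shrinking domains are classical in Cauchy--Kovalevskaya theory \cite{Ni}. The Cauchy problem needs $\kappa>1$, and then the high modes lose half a derivative. We show that the linear problem nevertheless remains solvable for variable coefficients, with enough gain for a fixed-point argument. The proof adapts H\"ormander's commutator method \cite[Ch.~VIII]{Ho}; compare \cite{Ta} for Carleman estimates with partially analytic coefficients.

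Section \ref{s2} derives the equation, and Section \ref{s3} states the existence theorem for it. Section \ref{s4} proves the Carleman estimate, and Section \ref{s5} completes the existence proof. Theorems \ref{main} and \ref{germ} and Corollary \ref{simons} follow in Section \ref{s6}, and Theorem \ref{bvp} in Section \ref{s7}.

\section{The Minimal Surface Equation}\label{s2}

Put $\tau=\log r$. The edge derivatives are $V_0=\del_\tau$, $V_p=r\del_{t_p}$ for $1\le p\le k$, and the projections $V_{k+1},\dots,V_{k+N}$ to $T\Sigma$ of the coordinate vector fields of $\R^N$. They act on sections of $N\Sigma$ by the normal connection, and $\sum_{p>k}V_p^2=-\nabla_\Sigma^*\nabla_\Sigma$. Write $Jv=(v,V_0v,\dots,V_{k+N}v)$. We regard all bundles over $\Sigma$ as subbundles of trivial ones. For $\vartheta\in\{0,1\}$ set
\[
\cL_\vartheta=(\del_\tau+\tfrac n2)^2-\nu^2-\vartheta r^2|D|^2,\qquad \nu^2=L_\Sigma+\tfrac{(n-2)^2}4 .
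\]
The Jacobi operator of $X_0$ sends $rv$ to $r^{-1}\cL_1v$. We study equations
\begin{equation}\label{E}
\cL_\vartheta v+\sum_{p\ge1,\,q\ge0}a^{pq}(t,r,x,Jv)V_pV_qv=b(t,r,x,Jv),
\end{equation}
in which the $a^{pq}$ are \emph{scalar} and $\del_\tau^2$ does not occur in the sum.

Given functions $\hat\xi,\hat\alpha$ of $(t,r)$, consider
\begin{equation}\label{F}
F=\big(t,\ \hat\xi+rB(\sfc)\exp_xv\big),\qquad \sfc=(d_t\hat\xi,\hat\alpha),\quad \sfe_0=(\del_r\hat\xi,V\sfc),\quad \sfe=(\sfe_0,Jv).
\end{equation}

\begin{lm}\label{eqn}
If $\sfc$ and $\sfe$ are small, $F$ is minimal if and only if a section $\mathcal M$ of $N\Sigma$ vanishes. It has the following properties.
\begin{enumerate}
\item[(A)] $\mathcal M=G_1(x,\sfc,\sfe)\sfe+G_2(x,\sfc,\sfe)V\sfe$, where $G_1,G_2$ are smooth, and analytic in $(\sfc,\sfe)$.
\item[(B)] The linearization of $\mathcal M$ at $(\hat\xi,\hat\alpha,v)=0$ is $\cL_1\big(r^{-1}\hat\xi^\perp+(\hat\alpha x)^\perp+v\big)$.
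\item[(C)] Up to an invertible factor, $\mathcal M=0$ is an equation \eqref{E} with $\vartheta=1$. Its coefficients are analytic in $\zeta=Jv$ and in $(\sfc,\sfe_0,V\sfe_0)$. At $\zeta=0$, both $a$ and $\del_\zeta b$ vanish if $(\sfc,\sfe_0,V\sfe_0)=0$, and $b$ vanishes if $(\sfe_0,V\sfe_0)=0$.
\end{enumerate}
\end{lm}

\begin{proof}
The fields $e_p=r^{-1}V_p$ satisfy $\sum e_p\otimes e_p=g_0^{-1}$, where $g_0$ is the metric of $X_0$. The derivatives $e_pF$ are analytic functions of $(\sfc,\sfe)$. Hence the inverse of the induced metric is $\sum g^{pq}e_p\otimes e_q$, with $g^{pq}$ analytic in $(\sfc,\sfe)$ and equal to $\delta^{pq}$ at $0$. The projection $\Pi$ onto $N_x\Sigma$ along the image of $dF$ is also analytic. Put
\[
\mathcal M=\Pi\sum g^{pq}V_p(e_qF).
\]
This is $r\Pi$ applied to the mean curvature vector. It is affine in $V\sfe$. When $\sfe=V\sfe=0$, it equals the same expression for the minimal cone $\Cn(\sfc)$, so it vanishes. This gives (A). Part (B) holds because the linearized mean curvature is the Jacobi operator applied to the normal part of the variation.

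Second derivatives of $v$ enter as $\mathcal E\sum g^{pq}V_pV_qv$, where $\mathcal E=\Pi B\,d_v\exp_x$ is an endomorphism of $N_x\Sigma$ close to the identity. Multiply by $(g^{00}\mathcal E)^{-1}$, and replace $V_0V_q$ by $V_qV_0$ modulo first-order terms. This gives \eqref{E}. The vanishing statements follow from (A) and (B).
\end{proof}

\section{The Cauchy Problem at the Edge}\label{s3}

\begin{defn}
The coefficients of \eqref{E} are {\bf admissible of width $\sigma$} if they are smooth for $|\im t|<\sigma$, $0<r<\sigma$ and $|\zeta|<\zeta_0$, holomorphic in $(t,\zeta)$, and each $(\tau,x)$-derivative of $a$, $b$ and $r^{-2\epsilon}b|_{\zeta=0}$ is bounded. Let $\delta_j$ be the supremum of the $(\tau,x)$-derivatives of order at most $j$ of $(a,\del_\zeta b)|_{\zeta=0}$. Let $\eta_j$ be the same quantity for $r^{-2\epsilon}b|_{\zeta=0}$.
\end{defn}

Constants below may depend on $\zeta_0$ and on the bounds in this definition.

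\begin{thm}\label{CK}
Let $0<R<\sigma$ and $\vartheta\in\{0,1\}$, and let $(a,b)$ be admissible of width $\sigma$. If $\delta_{s+1}+\eta_{s+1}$ is small enough, then \eqref{E} has a smooth solution on $0<r\le R$. It is holomorphic in $t$ on a fixed strip, where it obeys $|v|_{j,\epsilon}\le C_j\eta_{j+s+1}$ for all $j$.

If $(u,v)\mapsto\sum a^{pq}(Ju)V_pV_qv-b(Ju)$ commutes with one of the involutions $v(t)\mapsto\overline{v(\pm t)}$, then the solution may be chosen invariant under it.
\end{thm}

We first introduce the function spaces. Put $Z=T^k\times\Sigma$ and $s_0=k+n$, so that $s=2s_0+4$. For a subadditive weight $w:\mathbb Z^k\to[0,\infty)$, let $\|f\|_{i,w}=\|e^{w(D)}f\|_{H^i(Z)}$.

\begin{lm}\label{alg}
The following hold with constants independent of $w$.
\begin{enumerate}
\item[(A)] $\sum_\ell e^{w(\ell)}\sup_\Sigma|f_\ell|\le C\|f\|_{s_0,w}$ and $\|fg\|_{0,w}\le C\|f\|_{s_0,w}\|g\|_{0,w}$.
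\item[(B)] $\|fg\|_{i,w}\le C\|f\|_{i,w}\|g\|_{i,w}$ for $2s_0\le i\le s$.
\item[(C)] If $i,i'\le s$ and $i+i'\le s+1$, then
$\|\nabla_Z^if\,\nabla_Z^{i'}g\|_{0,w}\le C(\|f\|_{s,w}\|g\|_{s-1,w}+\|f\|_{s-1,w}\|g\|_{s,w})$.
\end{enumerate}
\end{lm}

\begin{proof}
The first bound follows from $H^n(\Sigma)\subseteq L^\infty$ and $\sum\br\ell^{-2k}<\infty$. The second follows from subadditivity and Young's convolution inequality. For (B) and (C), apply (A) to the factor carrying fewer derivatives, using the Leibniz rule in (B).
\end{proof}

Choose $\kappa>1$ and $R<R_1<R_2$ with $\kappa R_2<\sigma_1<\sigma$. Put $\rho(r)=\sigma_1-\kappa r$, and write $\|\cdot\|_{i,\rho}$ for the norm with $w=\rho(r)|\ell|$. Define
\begin{align*}
\|f\|_{\cY^i}^2&=\int_\R r^{-2\epsilon}\|f\|_{i,\rho}^2\,d\tau,\\
\|f\|_\cI&=\|\mathbf 1_{r\le R_2}f\|_{\cY^s}+\operatorname*{ess\,sup}_{r\le R_2}\,r^{-\epsilon}\big(\|f\|_{s-1,\rho}+\|\del_\tau f\|_{s-2,\rho}\big).
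\end{align*}
Where $\rho<0$, elements of $\cY^i$ are formal Fourier series in $t$. This is harmless, since all variable coefficients will vanish for $r\ge R_2$.

By Lemma \ref{alg}, $\cI$ is a Banach algebra. Multiplication by $c$ is bounded on it when
\[
\|c\|_*:=\sup_{r\le R_2}(\|c\|_{s,\rho}+\|\del_\tau c\|_{s,\rho})<\infty .
\]
Since $\sigma_1<\sigma$, Cauchy's estimates bound $\|\cdot\|_*$ geometrically on the Taylor coefficients in $\zeta$ of $a$ and $b$. Summing the series gives, for small $\theta$ and $\|Ju\|_\cI\le\theta$,
\begin{equation}\label{comp}
\|a(0)\|_*\le C\delta_{s+1},\qquad\|a(Ju)-a(0)\|_\cI\le C\theta,\qquad\|b(Ju)\|_\cI\le C(\eta_{s+1}+\delta_{s+1}\theta+\theta^2).
\end{equation}

\section{The Carleman Estimate}\label{s4}

In this section $\nabla$ denotes derivatives in $(\tau,x)$, and $\|\cdot\|$ is the norm of $L^2(\R\times Z)$. For a function $a=\sum a_\mu(\tau,x)e^{i\mu\cdot t}$ vanishing for $r\ge R_2$, put
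\[
[a]=\sup_{\tau,x}\sum_\mu\br\mu^3e^{\rho|\mu|}\big(|a_\mu|+|\nabla a_\mu|\big).
\]

\begin{prop}\label{solv}
If $[a^{pq}]\le\delta$ and $\delta$ is small, then $\cL'=\cL_\vartheta+\sum V_pa^{pq}V_q$ has a linear right inverse $G$ on $\cY^0$ with $\|JGf\|_{\cY^0}\le C\|f\|_{\cY^0}$.
\end{prop}

Put $\omega=r|D|$, $h=1+\omega$ and $m=\frac n2+\epsilon$. Conjugation by the isometry $r^{-\epsilon}e^{\rho|D|}:\cY^0\to L^2$ turns $\cL'$ into $P=P_0+E$, where
\[
P_0=(\del_\tau+m+\kappa\omega)^2-\nu^2-\vartheta\omega^2,\qquad E=\sum V_pA^{pq}\widetilde V_q .
\]
Here $A^{pq}=e^{\rho|D|}a^{pq}e^{-\rho|D|}$, $\widetilde V_0=V_0+\epsilon+\kappa\omega$, and $\widetilde V_q=V_q$ for $q\ge1$.

The letter $Y$ will denote any of $V_0,\dots,V_{k+N},i\omega$. Each is skew-symmetric up to a function of $x$. Their commutators are of first order in the $Y$'s, with coefficients depending only on $x$. Let $H_e^i$, $i=1,2$, be the Sobolev spaces they generate, and let $H_e^{-i}$ be the duals. Test sections $\psi$ are smooth with compact support, and we set
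\[
\cN(\psi)=\|h^{3/2}\psi\|+\|h^{1/2}\nabla\psi\|+\|h^{-1/2}\nabla^2\psi\|.
\]
This controls $\|h^{1/2}Y\psi\|$ and $\|h^{-1/2}YY'\psi\|$. Integration by parts gives, for any $\theta>0$,
\begin{equation}\label{interp}
\|h^{1/2}\nabla\psi\|^2\le C\cN(\psi)\|h^{3/2}\psi\|,\qquad\|\psi\|_{H^1_e}\le\theta\cN(\psi)+C_\theta\|h^{-1/2}\psi\|.
\end{equation}

\subsection{The Coefficients}
\begin{lm}\label{coef}
Let $A,A'$ be the conjugates of $a,a'$ as above.
\begin{enumerate}
\item[(A)] For $|\beta|\le2$, the operators $h^\beta Ah^{-\beta}$ and $h^\beta[Y,A]h^{-\beta}$ have norm at most $C[a]$. The same holds for $A^*$.
\item[(B)] $\|h^{1/2}[A,A'^*]h^{1/2}\|\le C[a][a']$.
\end{enumerate}
\end{lm}

\begin{proof}
We have $A=\sum a_\mu S_\mu$, where $S_\mu e^{i\ell\cdot t}=e^{\rho(|\ell+\mu|-|\ell|)}e^{i(\ell+\mu)\cdot t}$. For $r\le R_2$ this has norm at most $e^{\rho|\mu|}$. Conjugation by $h^\beta$ costs a factor $C\br\mu^{|\beta|}$. Commuting with $Y$ costs $C|\mu|$ or differentiates $a_\mu$. This proves (A).

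Both $S_\mu S_{\mu'}^*$ and $S_{\mu'}^*S_\mu$ send $e^{i\ell\cdot t}$ to multiples of $e^{i(\ell+\mu-\mu')\cdot t}$. The two multiples are exponentials of numbers which are at most $\rho(|\mu|+|\mu'|)$ and which differ by
\[
2\rho\big(|\ell|+|\ell+\mu-\mu'|-|\ell+\mu|-|\ell-\mu'|\big)=O\big(\br\mu^2\br{\mu'}^2\br\ell^{-1}\big).
\]
The bound follows from the Hessian of $|\cdot|$ when $|\ell|\ge2(|\mu|+|\mu'|)$, and from the triangle inequality otherwise. The two factors $h^{1/2}$ cost at most $C\br\ell\br\mu\br{\mu'}$. Since the $a_\mu$ and $a'_{\mu'}$ are scalars, summation gives (B).
\end{proof}

\subsection{The Commutator Estimate}
\begin{lm}\label{high}
For small $\delta$,
\begin{align}
\cN(h^{-1}\psi)&\le C\big(\|h^{-1}P^*\psi\|+\|h^{-3/2}\psi\|\big),\label{h1}\\
\cN(h^{-3/2}\psi)&\le C\big(\|h^{-3/2}P_0^*\psi\|+\|h^{-2}\psi\|\big).\label{h2}
\end{align}
\end{lm}

\begin{proof}
Put $c=\kappa^2-\vartheta>0$. The principal part of $P^*$ is $Q=Q_0+Q_1$, where
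\[
Q_0=\del_\tau^2-\nabla_\Sigma^*\nabla_\Sigma+c\,\omega^2-2\kappa\omega\del_\tau
\]
and $Q_1$ is a linear combination of terms $(A^{pq})^*YY'$. Thus $Q$ is a sum of monomials $T=AYY'$, with $A$ constant for those in $Q_0$. Put $T^\dagger=A^*YY'$, and define $Q^\dagger$ and $Q_0^\dagger$ term by term. Then $Q_0^\dagger=Q_0+4\kappa\omega\del_\tau$.

\emph{Step 1.} Let $T=A_1Y_1Y_2$ and $U=A_2Y_3Y_4$ be monomials, at least one of them from $Q_1$. We claim that
\begin{equation}\label{swap}
\big|\br{T\psi,U\psi}-\br{U^\dagger\psi,T^\dagger\psi}\big|\le C\delta\cN(\psi)^2 .
\end{equation}
Put $K=A_2^*A_1$. The first pairing is $\br{KY_1Y_2\psi,Y_3Y_4\psi}$. By Lemma \ref{coef}(B), the second is $\br{KY_3Y_4\psi,Y_1Y_2\psi}$ up to an error of the allowed size.

To pass from one to the other, it suffices to interchange two $Y$'s within a pair, or the two outer ones $Y_1$ and $Y_3$. The former produces a commutator $[Y,Y']$. For the latter, integrate by parts twice. This produces terms containing $[Y_1,Y_3]$, $[Y_1,K]$, $[Y_3,K]$ or $Y+Y^*$. Each error therefore pairs at most two derivatives of $\psi$ with at most one, through $K$ or $[Y,K]$. By Lemma \ref{coef}(A), it is at most $C\delta\cN(\psi)^2$. This proves \eqref{swap}.

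Summing over pairs of monomials gives
\begin{equation}\label{comm}
\|Q_0\psi\|^2-\|Q_0^\dagger\psi\|^2\le\|Q\psi\|^2+C\delta\cN(\psi)^2 .
\end{equation}
Lemma \ref{coef}(A) also gives
\begin{equation}\label{Q0}
\|h^{-1/2}Q_0\psi\|\le\|Q\psi\|+C\delta\cN(\psi).
\end{equation}

\emph{Step 2.} Since $\del_\tau\omega=\omega$, integration by parts in each Fourier mode yields
\begin{align*}
\tfrac1{4\kappa}\big(\|Q_0\psi\|^2-\|Q_0^\dagger\psi\|^2\big)&=\int\omega\big(|\del_\tau\psi|^2-|\nabla_\Sigma\psi|^2+3c\,\omega^2|\psi|^2\big),\\
\re\br{Q_0\psi,\omega\psi}&=\int\omega\big(-|\del_\tau\psi|^2-|\nabla_\Sigma\psi|^2+c\,\omega^2|\psi|^2\big)+\int\big(\tfrac\omega2+2\kappa\omega^2\big)|\psi|^2 .
\end{align*}
Subtract the second line from the first. Using $c>0$, \eqref{comm} and \eqref{Q0}, we obtain
\[
\|h^{3/2}\psi\|^2\le C\big(\|Q\psi\|^2+\delta\cN(\psi)^2+\|h\psi\|^2\big).
\]
The elliptic estimate for $\del_\tau^2-\nabla_\Sigma^*\nabla_\Sigma$ on $\R\times\Sigma$, applied to $h^{-1/2}\psi$, and \eqref{interp} give
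\[
\cN(\psi)\le C\big(\|h^{-1/2}Q_0\psi\|+\|h^{3/2}\psi\|\big).
\]
For small $\delta$, these two bounds and \eqref{Q0} imply $\cN(\psi)\le C(\|Q\psi\|+\|h\psi\|)$.

\emph{Step 3.} By Lemma \ref{coef}(A), $\|(h^{-1}P^*h-Q)\psi\|\le C\|\psi\|_{H^1_e}+C\delta\cN(\psi)$. Absorb these terms using \eqref{interp}, and replace $\psi$ by $h^{-1}\psi$. This gives \eqref{h1}. The same argument with $E=0$, and $h^{3/2}$ in place of $h$, gives \eqref{h2}.
\end{proof}

\subsection{Low Frequencies}
\begin{lm}\label{low}
$\|\psi\|\le C\|h^{-3/2}P_0^*\psi\|$.
\end{lm}

\begin{proof}
Separate variables, so that $\nu^2$ is a real number and $\omega=r|\ell|$. Put $f=P_0^*\psi$. For $\ell=0$, the operator $(\del_\tau-m)^2-\nu^2$ is invertible on $L^2(\R)$. This holds uniformly in $\nu$, because $|m-|\re\nu||\ge\epsilon$.

For $\ell\ne0$, a translation in $\tau$ reduces us to $\omega=e^\tau$. The left side of \eqref{h2} controls $\|\psi\|$ and $|\nu|^2\|h^{-2}\psi\|$. The last term of \eqref{h2} can therefore be absorbed if $|\nu|$ is large. For the finitely many other $\nu$, its part in $\{\omega\ge\omega_1\}$ can be absorbed if $\omega_1$ is large. It remains to bound $\psi$ on $\{\omega\le\omega_1\}$.

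The function $g=e^{-m\tau-\kappa\omega}\psi$ vanishes for large $\omega$ and solves
\[
g_{\omega\omega}+\omega^{-1}g_\omega-(\nu^2\omega^{-2}+\vartheta)g=\omega^{-m-2}e^{-\kappa\omega}f .
\]
For any fixed $\omega_0>0$, Gronwall's inequality, integrated from the right, gives
\[
\sup_{[\omega_0,\omega_1]}(|g|+|g_\omega|)\le C\int_{\omega_0}^\infty\omega^Ce^{(1-\kappa)\omega}|f|\,d\omega\le C\|h^{-3/2}f\|,
\]
since $\kappa>1$. If $\omega_0$ is small, then on $\{\omega\le2\omega_0\}$ the operator $P_0^*$ is a small perturbation of the invertible operator $(\del_\tau-m)^2-\nu^2$. Apply the resulting estimate to $\psi$ times a cut-off. The commutator is supported in $[\omega_0,2\omega_0]$, where $\psi$ and its derivative have just been bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{solv}]
Lemmas \ref{low} and \ref{coef}(A) give
\[
\|\psi\|\le C\|h^{-3/2}P^*\psi\|+C\|h^{-3/2}E^*\psi\|\le C\|h^{-1}P^*\psi\|+C\delta\cN(h^{-1}\psi).
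\]
Together with \eqref{h1}, this yields $\|\psi\|\le C\|h^{-1}P^*\psi\|$. By the Riesz representation theorem, each $f\in L^2$ determines linearly a weak solution of $Pw=f$ with $\|hw\|\le C\|f\|$.

The operator $S=h^2-\del_\tau^2+\nabla_\Sigma^*\nabla_\Sigma$ is an isomorphism $H_e^i\to H_e^{i-2}$ for $i=0,1,2$. For $i=1$ this is positivity. For $i=2$, pair $S\psi$ with $h^2\psi$ and use elliptic regularity. The case $i=0$ follows by duality. By Lemma \ref{coef}(A), $E$ has norm $O(\delta)$ between the same spaces, so $S-E$ is also an isomorphism. Now
\[
(S-E)w=(S+P_0)w-f\in H_e^{-1},
\]
because $S+P_0$ has no second derivatives in $(\tau,x)$ and $hw\in L^2$. Uniqueness in $L^2$ gives $\|w\|_{H^1_e}\le C\|f\|$. Undoing the conjugation proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{CK}}\label{s5}

We first raise the tangential regularity. Write $\cL_a=\cL_\vartheta+\sum a^{pq}V_pV_q$.

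\begin{prop}\label{lin}
Suppose that $a=a'+a''$ and $f$ vanish for $r\ge R_2$, and that $\|a'\|_*+\|a''\|_\cI\le\delta$ is small. Then $\cL_av=f$ has a solution on $r\le R_2$ with $\|Jv\|_\cI\le C\|f\|_\cI$.
\end{prop}

\begin{proof}
By Lemma \ref{alg}(A), $[a]\le C\delta$, so Proposition \ref{solv} applies. For a large constant $c_0$, put $\Lambda=(c_0+|D|^2+L_\Sigma)^{s/2}$. As $s$ is even, this is an invertible differential operator on $Z$ with scalar principal symbol. It commutes with $\cL_\vartheta$ and with $|D|$.

For $g\in\cY^s$ put $v=\Lambda^{-1}G\Lambda g$. Separation of variables gives $\|Jv\|_{\cY^s}\le C\|g\|_{\cY^s}$. Since $p\ge1$ in the sum defining $\cL'$, the equation $\cL'\Lambda v=\Lambda g$ bounds $\del_\tau^2v$ in $\cY^{s-1}$ on $r\le R_2$. Hence $\del_\tau Jv$ is bounded there as well. Differentiating the weight in $\tau$ costs one derivative in $t$. The one-dimensional Sobolev inequality therefore gives
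\begin{equation}\label{sup}
\|Jv\|_{\cY^s}+\sup_{r\le R_2}r^{-\epsilon}\|Jv\|_{s-1,\rho}\le C\|g\|_{\cY^s}.
\end{equation}

Next, $\Lambda\cL_av=\Lambda g+\mathcal Rv$, where
\[
\mathcal Rv=\sum\big(\Lambda(a^{pq}V_pV_qv)-V_pa^{pq}V_q\Lambda v\big).
\]
The terms of top order in $v$ cancel. So $\mathcal Rv$ is a sum of terms $\nabla_Z^ia\,\nabla_Z^{i'}Jv$, with smooth bounded coefficients, where $i,i'\le s$ and $i+i'\le s+1$. Lemma \ref{alg}(C) and \eqref{sup} give $\|\mathcal Rv\|_{\cY^0}\le C\delta\|g\|_{\cY^s}$. Thus $g\mapsto\cL_av$ differs from the identity of $\cY^s$ by $O(\delta)$, and we may choose $g$ so that $\cL_av=f$.

Finally, this equation expresses $\del_\tau^2v$ through $f$ and first tangential derivatives of $Jv$. With \eqref{sup} and Lemma \ref{alg}(B), it bounds $r^{-\epsilon}\|\del_\tau Jv\|_{s-2,\rho}$.
\end{proof}

\begin{lm}\label{reg}
Suppose that the admissibility bounds hold for $|\im t|<\rho_1$ and $r<R_1$. Let $v\in W^{2,2}_{\rm loc}$ solve \eqref{E} there and be holomorphic in $t$, with $a(Jv)$ small. Suppose that the $C^{1/2}$ norm of $r^{-\epsilon}Jv$ in $(\tau,x)$ is at most a small $\theta$, uniformly in $t$. Then $|v|_{j,\epsilon}\le C_j(\theta+\eta_j)$ on any smaller strip and for $r\le R<R_1$.
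\end{lm}

\begin{proof}
For fixed complex $t$, regard \eqref{E} as an elliptic system on $\R\times\Sigma$, with all terms containing $t$-derivatives moved to the right. Suppose that $r^{-\epsilon}v$ is bounded in $C^{i,1/2}$ for some $i\ge1$. By Cauchy's estimates, so are its $t$-derivatives on a smaller strip. The coefficients, and $r^{-\epsilon}$ times the right side, are then bounded in $C^{i-1,1/2}$. Interior Schauder estimates on unit $\tau$-intervals give a bound in $C^{i+1,1/2}$. Iterate, writing $b(Jv)=b(0)+b_1(Jv)Jv$ to obtain the linear dependence on $\theta+\eta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CK}]
We use the Kakutani--Fan--Glicksberg theorem \cite{Fan}: a set-valued self-map of a nonempty compact convex subset of a Hausdorff locally convex space has a fixed point if its graph is closed and its values are nonempty and convex.

Multiply $a$ and $b$ by a cut-off equal to $1$ for $r\le R_1$ and to $0$ for $r\ge R_2$. Put $\theta=C_*\eta_{s+1}$ and $\mathcal K=\{u:\|Ju\|_\cI\le\theta\}$. This set is convex. It is compact in $C^1_{\rm loc}((0,R_2]\times Z)$, because the $Ju$ are locally uniformly Lipschitz and the norm is lower semicontinuous. Define
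\[
\mathcal T(u)=\{v\in\mathcal K:\ \cL_{a(Ju)}v=b(Ju)\}.
\]
By \eqref{comp} and Proposition \ref{lin}, this convex set is nonempty if $C_*$ is large and then $\delta_{s+1}+\eta_{s+1}$ is small. The graph is closed: along a convergent sequence, the coefficients converge locally uniformly and the second derivatives of $v$ converge weakly.

A fixed point solves \eqref{E} for $r\le R_1$. It is holomorphic for $|\im t|<\rho(R_2)$, where the equation persists by analytic continuation. Lemma \ref{reg} gives the estimates. In the presence of an involution, restrict $\mathcal K$ to its invariant elements. The values of $\mathcal T$ remain nonempty, since a solution can be averaged with its image.
\end{proof}

\section{Prescribing the Singular Set}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $R<\sigma'<\sigma$. On $|\im t|<\sigma'$, each derivative of $(\xi,\alpha)$ is bounded by a multiple of $\|(\xi,\alpha)\|_{\cD^\sigma}$. Take $(\hat\xi,\hat\alpha)=\chi(r)(\xi,\alpha)$ in \eqref{F}. Then $\sfe_0$ and its derivatives are $O(r\|(\xi,\alpha)\|_{\cD^\sigma})$. By Lemma \ref{eqn}(C), the coefficients are real and admissible of width $\sigma'$, with $\delta_j+\eta_j\le C_j\|(\xi,\alpha)\|_{\cD^\sigma}$. Theorem \ref{CK} gives a real solution obeying (III). Since $Jv=O(r^\epsilon)$, the blow-up at $(t,\xi(t))$ is $\Cn(d\xi(t),\alpha(t))$. This is not a plane, so (I) and (II) follow.
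\end{proof}

\begin{proof}[Proof of Theorem \ref{germ}]
Use an analytic orthonormal frame to identify $N_z\Gamma$ with $\R^N$, and assume that $\Theta(z_0,x)=x$. We seek $X$ in the form
\[
\exp_z\big(\tilde r\,(\Theta(z,x)+v)\big),\qquad v\in N_x\Sigma .
\]
In Fermi coordinates the metric is $g_\Gamma+dy^2+O(|y|)$. The derivation of Lemma \ref{eqn} applies, with additional Christoffel terms that carry a factor $\tilde r$. It gives an equation \eqref{E}, written with $\vartheta=0$ and with the edge derivatives $\tilde r\del_z$. The coefficients are real analytic in $(z,\tilde r,x,Jv)$ up to $\tilde r=0$.

If we set $\tilde r=0$ and delete the terms containing $\tilde r\del_z$, what remains is the minimal surface equation in $N_z\Gamma$. It is solved by $v=0$ for each $z$, and its linearization at $z_0$ is $\cL_0$.

(I) Choose analytic coordinates $z$ centered at $z_0$. For small $\lambda>0$, make the complex substitution
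\[
z_p=\lambda(e^{it_p}-1),\qquad\tilde r=\lambda^2r,\qquad\text{so that}\qquad\tilde r\del_{z_p}=-i\lambda e^{-it_p}V_p .
\]
The result is an equation \eqref{E} on $T^k$ with $\vartheta=0$. It is admissible of width $2$, uniformly in $\lambda$, and $\delta_j+\eta_j=O(\lambda)$. Since $z(-t)=\overline{z(t)}$ for real $t$, it commutes with $v(t)\mapsto\overline{v(-t)}$. Theorem \ref{CK} gives an invariant solution, holomorphic near $t=0$. Invariance makes it real for imaginary $t$, that is, for real $z$ near $0$. As $Jv=O(r^\epsilon)$, it defines the required $X$.

(II) Now $\Theta(z,x)=x$. We use two classical facts \cite{Ca,Gr}. A closed real-analytic manifold embeds analytically in a Euclidean space, hence in a torus $T^K$. An analytic function on a closed analytic submanifold of a real-analytic manifold extends analytically.

Express all derivatives along $\Gamma$ through finitely many analytic vector fields $W_i$ spanning $T\Gamma$, and put $\tilde r=\lambda r$. The coefficients become
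\[
a=a_\Cn+\lambda a_1,\qquad b=b_\Cn+\lambda(rb_1+b_2\zeta).
\]
Here $a_\Cn,b_\Cn$ are the coefficients for graphs over $\Cn$ in $\R^N$, and $a_1,b_1,b_2$ are analytic in $(\lambda,z,r,x,\zeta)$. Extend $a_1,b_1,b_2$ and the $W_i$ from $\Gamma$ to $T^K$. By compactness, the extended equation is admissible of some width $\sigma>0$, uniformly for small $\lambda$, and $\delta_j+\eta_j=O(\lambda)$. Theorem \ref{CK}, with $\vartheta=0$ and $R=\sigma/2$, gives a real solution. Since the $W_i$ are tangent to $\Gamma$, its restriction to $\Gamma$ solves the original equation.
\end{proof}

The corollary follows from a subcalibration argument in the manner of De Philippis and Paolini \cite{DP}. We change their exponent to make the inequality strict, so that it survives perturbation.

\begin{proof}[Proof of Corollary \ref{simons}]
For $y=(y',y'')\in\R^4\times\R^4$, put $u=|y'|$, $w=|y''|$ and $f=\frac27(u^{7/2}-w^{7/2})$. This function is $C^3$ away from $0$. The divergence $D_0$ of $\nabla f/|\nabla f|$ obeys
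\[
|\nabla f|^3D_0=3(u^{13/2}-w^{13/2})-\tfrac{11}2(uw)^{3/2}(u^{7/2}-w^{7/2}).
\]
Write $u/w=e^{2\theta}$ and use $\sinh\frac{7\theta}2\le\frac7{13}\sinh\frac{13\theta}2$ for $\theta\ge0$. For $u\ge w$, the right side is then at least $\frac1{26}(u^{13/2}-w^{13/2})$. By symmetry, $D_0$ has the sign of $f$, and $|D_0|\ge c\,\mathrm{dist}(y,\Cn)/|y|^2$.

Extend $v$ off the cone with a cut-off in the sphere. This gives a bi-Lipschitz map, smooth for $y\ne0$, which carries $\Gamma\times\Cn$ to $X$; in Theorem \ref{main} take $\Gamma=T^k$. The pulled-back metric $g'$ and the product metric $g_0$ obey $|y|^j|\nabla^j(g'-g_0)|\le\eta$ for $j\le2$. Here $\eta$ is as small as we like after shrinking $\delta$ or $U$.

Let $\mathbf n$ be the unit gradient of $f$ for $g'$, and let $D'=\mathrm{div}_{g'}\mathbf n$. Both $D'$ and $D_0$ vanish on $\Gamma\times\Cn$, by minimality, and $|\nabla(D'-D_0)|\le C\eta|y|^{-2}$. Hence $|D'-D_0|\le C\eta\,\mathrm{dist}(y,\Cn)/|y|^2$, and $D'$ also has the sign of $f$. If $\Omega'$ is a compactly supported modification of $\Omega=\{f>0\}$, the divergence theorem gives
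\[
0\le\int(\mathbf 1_\Omega-\mathbf 1_{\Omega'})D'\le\mathrm{Per}(\Omega')-\mathrm{Per}(\Omega).
\]
The set $\{y=0\}$ contributes nothing, since $\mathbf n$ is bounded and this set has codimension $8$. Finally, a closed analytic curve in $\R^9$ has an analytic orthonormal normal frame, so Theorem \ref{germ}(II) applies to it.
\end{proof}

\section{Prescribing the Boundary Values}\label{s7}

To avoid the loss of regularity in \cite{MP}, we smooth the edge data at scale $r$. Edge traces are extended to the interior for a similar purpose in \cite{HaSp}. In this section $F$ is the map \eqref{F} with
\[
(\hat\xi,\hat\alpha)=\chi(r\br D)(\xi,\alpha),\qquad\br D=(1+|D|^2)^{1/2}.
\]

\begin{lm}\label{compare}
Let $(\xi,\alpha)$ be smooth and small in $C^{k+5}$. For $|v|_{1,\epsilon}$ small, the submanifold $X(\xi,\alpha,v)$ is the closure of the image of $F$ for a section $\tilde v$ with the same boundary value. The norm $|\tilde v|_{j,\epsilon}$ is finite when $|v|_{j,\epsilon}$ is, and tends to $0$ with $|v|_{j,\epsilon}+\|(\xi,\alpha)\|_{C^{j+k+4}}$. The same holds with the two parametrizations exchanged.
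\end{lm}

\begin{proof}
For fixed $t$, each parametrization is $(r,x)\mapsto r\exp_xv$ followed by a map $y\mapsto\hat\xi+B(\sfc)y$, with $r=|y|$. These two maps are $C^1$-close to the identity and equal to it for $|y|\ge\frac12$. Both equal $\xi+B(d\xi,\alpha)y+O(|y|^2)$, since $1-\chi(r\br\ell)=O(r^2\br\ell^2)$. In the coordinates $(\tau,y/|y|)$, the transition map is therefore the identity plus $O(r)$. Its derivatives of order $j$, including those in $t$, obey this bound with constant controlled by $\|(\xi,\alpha)\|_{C^{j+k+4}}$. By the implicit function theorem, it carries small graphs to small graphs with the stated bounds.
\end{proof}

\subsection{The Linear and Nonlinear Estimates}
Fix $\gamma\in\{\epsilon/2,\epsilon\}$, $0\le\sigma<1$ and $\mu\in[0,\infty]$. Let $\beta(\ell)=\sigma\min(|\ell|,\mu)$, which is subadditive. For $u=(\xi,\alpha,v)$ define
\begin{align*}
\|f\|_{\mathbb Y}^2&=\int_{-\infty}^0r^{-2\gamma}\|f\|^2_{s,(1-r)\beta}\,d\tau,\\
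\|u\|_{\mathbb X}&=\|e^{\beta(D)}\xi\|_{H^{s+1+\gamma}}+\|e^{\beta(D)}\alpha\|_{H^{s+\gamma}}+\|Jv\|_{\mathbb Y}+\|VJv\|_{\mathbb Y}.
\end{align*}
Put $\mathbb Q(u)=(\mathcal M,v|_{r=1})\in\mathbb Y\times H^{s+3/2}(Z)$, and let $\mathbb L=d\mathbb Q_0$. All constants below are independent of $\mu$.

\begin{lm}\label{nonlin}
$\mathbb Q$ is analytic on a fixed ball in $\mathbb X$, and $\|\mathbb Q(u)-\mathbb Lu\|\le C\|u\|_{\mathbb X}^2$ there.
\end{lm}

\begin{proof}
The Fourier coefficients of $\sfe_0$ and $V\sfe_0$ vanish for $r\br\ell\ge1$, and are bounded by $Cr\br\ell(\br\ell|\xi_\ell|+|\alpha_\ell|)$. Since
\[
\int_{r\br\ell\le1}(r\br\ell)^2r^{-2\gamma}\,d\tau=C\br\ell^{2\gamma},
\]
both $\sfe$ and $V\sfe$ are bounded in $\mathbb Y$ by $C\|u\|_{\mathbb X}$. The norms $\|\sfc\|_{s,(1-r)\beta}$ and $\|\sfe\|_{s,(1-r)\beta}$ obey the same bound uniformly in $r$. For $\sfe$ this follows from the Sobolev inequality in $\tau$, since differentiating the weight costs only $\gamma+r|\ell|$. Now apply Lemmas \ref{eqn}(A) and \ref{alg}(B), and the trace theorem.
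\end{proof}

Choose an orthonormal eigenbasis $\phi_j$ of $L_\Sigma$, each of whose elements is a translation field, a rotation field, an element of $\cO$, or has eigenvalue greater than $n-1$. Modes in $\cO$ are called \emph{obstructed}. For the others, $\nu_j\ge0$, and we set
\[
w_{j\ell}=r^{-n/2}I_{\nu_j}(|\ell|r)\quad(\ell\ne0),\qquad w_{j0}=r^{\nu_j-n/2}.
\]
These are positive solutions of $\cL_1w=0$ in the mode $(j,\ell)$.

\begin{lm}\label{linbvp}
$\|u\|_{\mathbb X}\le C_\sigma\|\mathbb Lu\|$, and $\mathbb L$ is surjective if $\cO=0$. In an obstructed mode, $|v_{j\ell}|_{r=1}|\le C_\ell\|\cL_1v_{j\ell}\|_{\mathbb Y}$.
\end{lm}

\begin{proof}
The map $\xi\mapsto\xi^\perp$ is injective on $\R^N$. Otherwise $\Cn$ would be invariant under a translation, hence smooth at its vertex, hence a plane. By Lemma \ref{eqn}(B), in the mode $(j,\ell)$ we therefore have $\mathbb Lu=(\cL_1w,v|_{r=1})$, where
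\[
w=c\,r^{-\iota}\chi(r\br\ell)+v .
\]
Here $\iota=1$ for translations, $\iota=0$ for rotations, and $c=0$ otherwise. Let $\|\cdot\|$ be the $L^2(d\tau)$ norm with weight $r^{-\gamma}e^{(1-r)\beta}$. Put $H=1+|\nu_j|+r|\ell|$, $H_1=H|_{r=1}$ and $\|v\|_2=\sum_{i\le2}\|H^{2-i}\del_\tau^iv\|$. We must prove, uniformly in $j$ and $\ell$, that
\begin{equation}\label{mode}
\br\ell^{\iota+\gamma}e^\beta|c|+\|v\|_2\le C\big(\|\cL_1w\|+H_1^{3/2}\big|v|_{r=1}\big|\big).
\end{equation}
Since $\|r^{H_1}\|_2\le C_\sigma H_1^{3/2}$, we may subtract a multiple of $r^{H_1}$ and assume that $v|_{r=1}=0$.

Conjugation by the weight turns $\cL_1$ into $P=(\del_\tau+p)^2-\nu_j^2-r^2|\ell|^2$, with $p=\frac n2+\gamma+\beta r$. For $g$ vanishing at $r=1$,
\[
-\re\br{Pg,H^2g}=\int H^2\big(|\del_\tau g|^2+(\nu_j^2+r^2|\ell|^2-p^2)|g|^2\big)+O\Big(\int H^3|g|^2\Big).
\]
Because $\beta\le\sigma|\ell|$ and $\sigma<1$, the potential is at least $c_\sigma H^2-C_\sigma$. Hence $\|v\|_2\le C(\|\cL_1v\|+\|\mathbf 1_{H\le H_0}v\|)$ for some fixed $H_0$. This proves \eqref{mode} for all but finitely many $j$.

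Fix one of the remaining $j$. Use the variable $y=r\br\ell$, put $c'=c\br\ell^\iota$, and divide all norms by $\br\ell^\gamma e^\beta$. The weight becomes $y^{-\gamma}e^{-\beta y/\br\ell}$. Near $y=0$, $P$ is a small perturbation of a translation-invariant operator, which is invertible because $\frac n2+\gamma\ne|\re\nu_j|$. Also $\|\cL_1(y^{-\iota}\chi(y))\|\le C$. Therefore
\[
|c'|+\|v\|_2\le C\big(\|\cL_1w\|+|c'|+\|\mathbf 1_{y_0\le y\le y_1}v\|\big)
\]
for fixed $0<y_0<y_1$. If \eqref{mode} failed, we could take a normalized sequence with $\cL_1w\to0$, along which $\ell$ is constant or tends to infinity. By the last estimate, a subsequence would have a nonzero weak limit $(c',v)$ with $\cL_1w=0$. This $w$ would either vanish at the outer endpoint, or grow at most like $e^{\sigma y}$ times a power, in the $L^2$ sense.

Homogeneous solutions behave like $r^{-n/2\pm\nu_j}$ at $r=0$, with a logarithm if $\nu_j=0$. In an obstructed mode no nonzero solution has the form allowed for $w$. In the other modes exactly the multiples of $w_{j\ell}$ do. These are positive, and $I_{\nu_j}(y)$ grows like $y^{-1/2}e^y$. So $w=0$. Since $y^{-\iota}\chi(y)$ has infinite norm, $(c',v)=0$. This contradiction proves \eqref{mode}.

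In each mode, $\cL_1v=f$ can be solved near $r=0$ in the weighted space, by the same perturbation argument. The solution continues to $r=1$. In an unobstructed mode, adding a multiple of $w_{j\ell}$ achieves any boundary value. With \eqref{mode}, this gives surjectivity when $\cO=0$. In an obstructed mode, $\cL_1$ is bijective with no boundary condition, which gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{bvp}}
(I) Take $\gamma=\epsilon/2$ and $\mu=0$. By Lemma \ref{compare}, each $X\in\mathscr M$ gives a small $u\in\mathbb X$ with $\mathbb Q(u)=(0,\varrho)$. By Lemmas \ref{nonlin} and \ref{linbvp}, $\mathbb Q$ is injective on a small ball, and $\|u\|_{\mathbb X}\le C\|\varrho\|_{H^{s+3/2}}$.

Now fix $\sigma<1$, and let $\mathsf n(\mu)$ be the norm of $u$ with parameter $\mu$. It is finite and continuous for $\mu\in[0,\infty)$. Whenever it is small, the two lemmas give
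\[
\mathsf n(\mu)\le C_\sigma\|\varrho\|_{H^{s+3/2}}+C_\sigma\mathsf n(\mu)^2 .
\]
If $\varrho$ is small enough, continuity from $\mu=0$ gives $\mathsf n(\mu)\le2C_\sigma\|\varrho\|_{H^{s+3/2}}$ for all $\mu$. Let $\mu\to\infty$.

(II) Take $\gamma=\epsilon$, $\sigma=\frac12$ and $\mu=\infty$. Then $\mathbb L$ is an isomorphism. The inverse function theorem in Banach spaces gives a real-analytic map $\varrho\mapsto u$ with $\mathbb Q(u)=(0,\varrho)$. The pair $(\xi,\alpha)$ lies in $\cD^{1/2}$. For $r<\frac34$, the section $v$ is holomorphic on $|\im t|<\frac18$, and $r^{-\epsilon}Jv$ is bounded in $C^{1/2}$ by the Sobolev inequality in $\tau$. Lemmas \ref{eqn}(C) and \ref{reg} bound all the norms $|v|_{j,\epsilon}$ on $r\le\frac23$. For smooth $\varrho$, Schauder estimates up to the boundary do the same on $r\ge\frac23$. By Lemma \ref{compare}, the solution lies in $\mathscr M$ when $\varrho$ is small in $C^\infty$.

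(III) Let $u$ be as in (I). The first component of $\mathbb Lu$ is $O(\|u\|_{\mathbb X}^2)$. By Lemma \ref{linbvp}, $|\varrho_{j\ell}|\le C_\ell\|\varrho\|^2_{H^{s+3/2}}$ in each obstructed mode. Hence every element of the tangent cone is orthogonal to $\cO$.

Conversely, let $\dot\varrho$ be a real finite combination of unobstructed modes. It is the boundary value of a finite combination $w$ of the sections $w_{j\ell}e^{i\ell\cdot t}\phi_j$. We can write
\[
w=\chi(r)\big(r^{-1}\dot\xi+\dot\alpha x\big)^\perp+\dot v,
\]
where $\dot\xi,\dot\alpha$ are trigonometric polynomials and $\dot v=O(r^{2\epsilon})$ with all derivatives. In Definition \ref{def}, take $(\xi,\alpha)=\theta(\dot\xi,\dot\alpha)$ and $v=\theta\dot v+v'$. By Lemma \ref{eqn}, the equation for $v'$ has the form \eqref{E} and is admissible of width $2$. Moreover $\delta_j=O(\theta)$, and $\eta_j=O(\theta^2)$ because $\cL_1w=0$. Theorem \ref{CK} gives an element of $\mathscr M$ with boundary value $\theta\dot\varrho+O(\theta^2)$. Such $\dot\varrho$ are dense in the stated subspace, and the tangent cone is closed. This completes the proof. \qed

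\end{document}
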